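\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defini}[theorem]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\renewcommand{\labelenumi}{\roman{enumi})}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Fat}{\mathcal{F}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[Periodic Fatou components]{Periodic Fatou components in higher dimensional $p$-adic dynamics}
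\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We classify the periodic Fatou components of an endomorphism $f$ of the Berkovich projective space of any dimension over $\C_p$.
On an invariant component, either every orbit tends to the boundary, or the iterates $f^{n!}$ converge to a retraction onto a smooth closed analytic subspace on which $f$ is an automorphism.
The same alternative holds for polynomial maps.
We prove that the first case never occurs for Hénon maps, whatever their Jacobian, and so obtain a complete classification for these maps.
In contrast with Rivera-Letelier's theorem in dimension one, we show that the first case does occur on every projective space of dimension at least two.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fatou's classification theorem states that a periodic Fatou component of a complex rational map of degree at least two is an attracting basin, a parabolic basin, a Siegel disk or a Herman ring, see \cite{Milnor}.
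Let us call a Fatou component \emph{recurrent} if it contains a point whose orbit has a cluster point in that component. In this list, the parabolic basins are the only non-recurrent components.

\medskip

Extending this theorem is one of the basic problems of dynamics in several variables.
Over $\C$, recurrent components were described by Bedford and Smillie for Hénon maps \cite{BS}, and by Forn\ae ss, Sibony and Ueda for endomorphisms of the projective plane \cite{FS,Ueda}; see \cite{FR} for results in higher dimension.
Non-recurrent components are less well understood. Lyubich and Peters \cite{LP} classified them for Hénon maps of degree $d$ whose Jacobian has modulus less than $d^{-2}$, and described them on the projective plane under the assumption that the limit set is unique.

\medskip

The purpose of this paper is to solve the classification problem over the field $\C_p$, in the framework of Berkovich spaces \cite{Berk,Berk2}.

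In dimension one, the answer is due to Rivera-Letelier \cite{RL,RL2}, see also \cite{Ben}.
An invariant Fatou component is either an attracting basin or a domain of quasi-periodicity, on which $f^{n!}$ converges to the identity. In particular, it is always recurrent.
The proof relies on the tree structure of the analytic projective line.

In higher dimension, Fatou sets were introduced by Kawaguchi and Silverman on rigid points \cite{KS}, and by Rodríguez Vázquez on the Berkovich space \cite{RV}.
Allen, DeMark and Petsche studied quadratic Hénon maps over local fields and proposed to investigate them in the Berkovich setting \cite{ADP}.
The result closest to ours is a theorem of Xie \cite[Appendix A]{Xie} on endomorphisms of affinoid spaces. Under an assumption on the reduction of the map, he shows that the attractor is Zariski closed and that the map is semi-conjugate to its restriction to the attractor.
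However, a Fatou component need not contain any invariant affinoid domain, as we shall see. To our knowledge, no classification was available for endomorphisms of $\PP^N$ with $N\ge 2$, nor for Hénon maps.

\medskip

We consider two classes of maps.
If $f$ is an endomorphism of $\PP^N$ of degree at least $2$, its \emph{Fatou set} $\Fat(f)\subset \PP^{N,\an}$ is the set of points near which the iterates $f^n$ admit lifts to $\A^{N+1}$ that are uniformly bounded and uniformly bounded away from the origin.
This is the harmonic Fatou set of \cite{RV}, see Lemma \ref{lem green}, and for $N=1$ it is the usual Berkovich Fatou set.
If $f$ is a dominant polynomial map of $\A^N$, we let $\Fat(f)\subset\A^{N,\an}$ be the set of points near which the iterates are uniformly bounded.

A Fatou component is a connected component $\Omega$ of $\Fat(f)$. It is invariant if $f(\Omega)\subset\Omega$, and periodic if it is invariant under some iterate. Since $\Fat(f^m)=\Fat(f)$, it is enough to describe the invariant ones. We denote by $\dist$ the chordal distance.

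\begin{thmx}\label{thm a}
Let $f$ be an endomorphism of $\PP^N$ of degree at least $2$, or a dominant polynomial map of $\A^N$, defined over $\C_p$. Let $\Omega$ be an invariant Fatou component.

Then exactly one of the following holds.
\begin{enumerate}
\item Every orbit in $\Omega$ eventually leaves every compact subset of $\Omega$.
\item The iterates $f^{n!}$ converge locally uniformly on $\Omega$ to an analytic retraction $\rho:\Omega\to M$ onto a smooth, connected, closed analytic subspace $M$ of $\Omega$.
The map $f$ commutes with $\rho$ and induces an automorphism of $M$, and $\dist(f^n,f^n\circ\rho)\to0$ locally uniformly on $\Omega$.
The forward orbit of every compact subset of $\Omega$ is relatively compact in $\Omega$.
\end{enumerate}
\end{thmx}

The second case is that of recurrent components. In the first case we say that $\Omega$ is \emph{escaping}.
When $\dim M=0$, the component is the immediate basin of an attracting fixed point. When $\dim M=N$, we have $M=\Omega$ and the component is a domain of quasi-periodicity.

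\medskip

We next ask whether escaping components exist.
A Hénon map is a finite composition of maps of the form $(x,y)\mapsto(y,P(y)-ax)$, with $\deg P\ge2$ and $a\neq0$.
Its Jacobian determinant $\Jac f$ is constant, and $\Fat(f)$ is the interior of the set of points with bounded forward orbit.
For these maps Rivera-Letelier's classification extends in full, with no dissipativity assumption.

\begin{thmx}\label{thm b}
Every periodic Fatou component of a Hénon map $f$ over $\C_p$ is recurrent. More precisely:
\begin{enumerate}
\item If $|\Jac f|<1$, then every invariant Fatou component $\Omega$ is attracted either to an attracting fixed point, or to a smooth closed analytic curve $M\subset\Omega$ on which $f^{n!}$ converges to the identity.
\item If $|\Jac f|=1$, then every Fatou component is periodic, and $f^{n!}$ converges to the identity locally uniformly on $\Fat(f)$.
\item If $|\Jac f|>1$, then $\Fat(f)$ is empty.
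\end{enumerate}
\end{thmx}

The three possible values of $\dim M$ occur, around fixed points with suitable multipliers.
On the projective space the answer is the opposite one, over any base field.

\begin{thmx}\label{thm c}
Let $k$ be an algebraically closed field, complete for a nontrivial non-Archimedean absolute value. Let $N\ge2$ and $d\ge3$.

Then there exist an endomorphism $f$ of $\PP^N_k$ of degree $d$, an invariant Fatou component $\Omega$ and a triangle of lines $T$ disjoint from $\Omega$, such that the iterates $f^n$ tend to $T$ locally uniformly on $\Omega$. In particular, $\Omega$ is escaping.
Every orbit in $\Omega$ accumulates at each of the three vertices of $T$.
If $k=\C_p$, the map $f$ can be chosen with rational coefficients.
\end{thmx}

We do not discuss the wandering components of dissipative Hénon maps or of endomorphisms, and our proofs of Theorems \ref{thm a} and \ref{thm b} do use the arithmetic of $\C_p$.

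\medskip

Let us describe the proof of Theorem \ref{thm a}.
Over $\C$, one obtains the retraction as a limit of iterates by means of Montel's theorem, see \cite{Abate}.
Over $\C_p$, a bounded sequence of analytic maps has in general no uniformly converging subsequence. It has pointwise limits, which are continuous but become analytic only after a base change \cite{RV}.
We must therefore show that recurrence rules out the non-analytic limits.

Up to an error $\varepsilon$, the bounded analytic functions near a given point depend on finitely many coefficients.
If an orbit returns infinitely often near this point, the evaluations at the return points thus satisfy a linear relation modulo $\varepsilon$.
Applied to the iterates of $f$, this relation shows that the whole orbit satisfies a \emph{linear} recurrence modulo $\varepsilon$, with integral coefficients.
Over $\C_p$ such an orbit is precompact for the chordal distance, and we deduce that $f^{n!}$ converges to an analytic map $\rho$.

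It remains to see that $\rho$ takes no value on the boundary of $\Omega$.
For this we show that $\rho$ sends the Shilov boundary of a small affinoid domain to periodic points. At these points the differential of $f^n$ can be controlled by an exact ultrametric version of the avalanche principle of Goldstein and Schlag \cite{GS}, and the maximum principle then gives a bound on the whole domain.

\medskip

The paper is organized as follows.
Section \ref{sec general} gathers what we need on analytic spaces, bounded families and Fatou sets.
In Section \ref{sec almost} we prove that the iterates are almost periodic on a recurrent component, and in Section \ref{sec retraction} we complete the proof of Theorem \ref{thm a}.
Section \ref{sec henon} deals with Hénon maps.
Theorem \ref{thm c} is proved in Section \ref{sec escaping}, which depends only on Section \ref{sec general}.

\section{General facts on analytic spaces and Fatou sets}\label{sec general}

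In this section, $k$ is any algebraically closed field that is complete for a nontrivial non-Archimedean absolute value.
The letter $K$ always stands for a complete algebraically closed extension of $k$, which may vary, and $K^\circ$ for its valuation ring.
The norm of a vector or of a matrix is the largest absolute value of its entries.

\subsection{Affinoid domains}\label{sec affinoid}

For $S\subset\PP^{N,\an}$, we let $S(K)$ be the set of points of $\PP^N(K)$ lying over a point of $S$. Every point of $\PP^{N,\an}$ lies under a $K$-point for some $K$. The $k$-points are called rigid.

The chordal distance on $\PP^N(K)$ is the ultrametric
\[
\dist(a,b)=\frac{|\hat a\wedge\hat b|}{|\hat a|\,|\hat b|},
\]
where $\hat a,\hat b\in K^{N+1}$ are lifts of $a,b$. A linear change of coordinates modifies it by a bounded factor.
We denote by $\D^N\subset\PP^{N,\an}$ the open unit polydisk of the chart $z_0\ne0$. On $\D^N(K)$ one has $\dist(a,b)=|a-b|$, and every point at distance less than $1$ from $\D^N(K)$ belongs to $\D^N(K)$.
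We write $B(a,r)$ for the closed ball.
Given two analytic maps $g,h:V\to\PP^{N,\an}$, the above formula defines a continuous function $\dist(g,h)$ on $V$, whose supremum is denoted by $\dist_V(g,h)$. Uniform convergence always refers to this function.

\medskip

By an affinoid domain we mean a strictly $k$-affinoid domain $V$ of $\PP^{N,\an}$. We write $\Int V$ for its topological interior and $|\cdot|_V$ for the supremum norm, for which $\OO(V)$ is complete. The following facts are standard.
\begin{enumerate}
\item Rigid points are dense in $V$. If $V$ is connected, then it remains connected after any base change and satisfies the identity principle. Moreover, the complement in $V$ of the zero locus of a nonzero analytic function is path-connected. See \cite[\S\S 3.2--3.3]{Berk} and \cite{Ducros}.
\item The Shilov boundary $\Gamma(V)$ is a finite set on which $|\varphi|$ attains its maximum, for every $\varphi\in\OO(V)$. A point $\xi\in\Gamma(V)$ is the only point of $V$ having the same reduction as $\xi$. If $V$ is connected, no nonzero function vanishes at $\xi$. See \cite[\S 2.4]{Berk}.
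\item Let $V'\subset\Int V$ be an affinoid domain and let $\varepsilon>0$. There is a finite dimensional subspace $E\subset\OO(V')$ such that every $\varphi\in\OO(V)$ with $|\varphi|_V\le1$ satisfies $|\varphi-\psi|_{V'}\le\varepsilon$ for some $\psi\in E$.
\end{enumerate}
To get the last assertion, one embeds $V$ in a closed polydisk so that $V'$ lies in a polydisk of strictly smaller radii \cite[Proposition 2.5.9]{Berk}, and one truncates power series.

\begin{defini}
An affinoid domain $V$ is $\delta$-saturated, where $\delta\in|k^\times|$ and $\delta<1$, if $B(a,\delta)\subset V(K)$ for every $K$ and every $a\in V(K)$. It is saturated if this holds for some $\delta$.
\end{defini}

\begin{lemma}\label{lem saturated}
Every point of $\PP^{N,\an}$ has a basis of neighbourhoods that are connected saturated affinoid domains.
If $L$ is a compact subset of an open set $U$, there is $\delta>0$ such that $B(a,\delta)\subset U(K)$ for every $K$ and every $a\in L(K)$.
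\end{lemma}

\begin{proof}
We may assume that the point lies in $\D^N$. It has a basis of neighbourhoods defined in the closed unit polydisk by finitely many inequalities $\alpha_i\le|P_i|\le\beta_i$, where the $P_i$ are polynomials, $\alpha_i\in|k|$ and $\beta_i\in|k^\times|$. These sets are saturated because polynomials are Lipschitz. So are their connected components, because Berkovich balls are connected. The second assertion follows by compactness.
\end{proof}

If $V\subset\D^N$ is $\delta$-saturated, every $\varphi\in\OO(V)$ has a Taylor expansion
\begin{equation}\label{eq cauchy}
\varphi(v+w)=\sum_\nu\varphi_\nu(v)\,w^\nu,\qquad |\varphi_\nu|_V\le|\varphi|_V\,\delta^{-|\nu|},
\end{equation}
valid for $|w|\le\delta$. We refer to these bounds as Cauchy's estimates.

\subsection{Bounded families}

We shall use the first two theorems of \cite{RV} in the following form. Here $\pi:Y_K\to Y$ is the base change map, and $\sigma:Z\to Z_K$ is the canonical continuous section of the base change map, which sends a $k$-point to the same point viewed as a $K$-point.

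\begin{theorem}[\cite{RV}]\label{thm montel}
Let $X$ be a $\sigma$-compact open subset of $\PP^{N,\an}$ and let $Y$ be a closed polydisk with radii in $|k^\times|$.
Every sequence of analytic maps from $X$ to $Y$ has a subsequence converging pointwise to a continuous map $\varphi$.
Every point of $X$ has an affinoid neighbourhood $Z$ on which $\varphi=\pi\circ\Phi\circ\sigma$, for some extension $K$ and some $K$-analytic map $\Phi:Z_K\to Y_K$.
\end{theorem}

\begin{defini}
A family of analytic maps from an affinoid domain $V$ to $\PP^{N,\an}$ is bounded if there is $C>0$ such that each member $g$ has a lift $\hat g\in\OO(V)^{N+1}$ with $C^{-1}\le|\hat g|\le C$ on $V$.
A family defined on an open set is locally bounded if it is bounded on some affinoid neighbourhood of each point.
\end{defini}

\begin{prop}\label{prop bounded}
Let $(g_n)$ and $(h_n)$ be locally bounded sequences on a connected open set $U\subset\PP^{N,\an}$.
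\begin{enumerate}
\item Every rigid point of $U$ is the centre of a ball on which the $g_n$ are uniformly Lipschitz.
\item Every point of $U$ has an open neighbourhood on which a subsequence of $(g_n)$ converges pointwise to a continuous map.
\item Let $\theta_n$ be either $\dist(g_n,h_n)$, or $|P(\hat g_n)|/|\hat g_n|^{\deg P}$ for a fixed homogeneous polynomial $P$. If $\theta_n\to0$ at every rigid point of a nonempty open subset of $U$, then $\theta_n\to0$ locally uniformly on $U$.
\end{enumerate}
\end{prop}

\begin{proof}
The first two assertions follow by applying Cauchy's estimates and Theorem \ref{thm montel} to the lifts.

For the third one, let $U'$ be the largest open subset of $U$ at whose rigid points $\theta_n\to0$. As $U$ is connected, it suffices to prove that the convergence is uniform near any point $u\in U$ of the closure of $U'$.
Choose a connected $\sigma$-compact open neighbourhood $X$ of $u$, inside an affinoid domain on which both sequences are bounded.
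Up to a bounded factor, $\theta_n$ is the norm of $\varphi_n=\hat g_n\wedge\hat h_n$, or of $\varphi_n=P(\hat g_n)$, and the maps $\varphi_n$ take values in a fixed polydisk.

Let $\varphi$ be the pointwise limit of a subsequence, as in Theorem \ref{thm montel}. By continuity, it vanishes on the nonempty open set $U'\cap X$.
Take a point of $X$ in the closure of the interior of $\{\varphi=0\}$, and let $Z$ and $\Phi$ be given by the theorem at this point, with $Z$ connected.
Then $\Phi$ vanishes at the $k$-points of some ball contained in $Z$, hence on the base change of this ball, hence on $Z_K$. So $\varphi=0$ on $Z$.
It follows that $\varphi=0$ on $X$.
Therefore the whole sequence $\varphi_n$ tends to $0$ at every point of $X$. Since Shilov boundaries are finite, the convergence is uniform on every affinoid domain contained in $X$.
\end{proof}

\subsection{The Fatou set}\label{sec fatou}

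For both classes of maps considered in the introduction, the iterates form a locally bounded family on $\Fat(f)$. In the polynomial case one uses the lifts $(1,f^n)$.
It is immediate that $f^{-1}(\Fat(f))\subset\Fat(f)$ and that $\Fat(f^m)=\Fat(f)$.

\medskip

Let now $f$ be an endomorphism of $\PP^N$ of degree $d\ge2$, with homogeneous lift $F$.
The Green function $G=\lim d^{-n}\log|F^n|$ is continuous on $\A^{N+1,\an}\setminus\{0\}$, and satisfies
\[
G\circ F=d\,G,\qquad G(\lambda z)=G(z)+\log|\lambda|,\qquad G(z)=\log|z|+O(1),
\]
see \cite{KS} and \cite[\S7]{RV}.
The harmonic Fatou set of \cite{RV} is the set of points near which condition ii) below holds. Its description by bounded lifts appears in \cite[\S 7]{RV}. We give a proof because we need condition iii).

\begin{lemma}\label{lem green}
Let $V$ be an affinoid domain of the chart $z_0\neq0$, and set $s=(1,z_1/z_0,\dots,z_N/z_0)$. The following are equivalent.
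\begin{enumerate}
\item The iterates of $f$ form a bounded family on $V$.
\item The function $G\circ s$ is a uniform limit on $V$ of functions $b\log|h|$, with $b\in\R$ and $h\in\OO(V)^\times$.
\item One has $G\circ s=\sum_{i=1}^r a_i\log|u_i|$, with $a_i\in\R$ and $u_i\in\OO(V)^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $F_n$ are bounded lifts, then $F^n\circ s=h_nF_n$ for some unit $h_n$, and $d^{-n}\log|h_n|$ converges uniformly to $G\circ s$. Thus i) implies ii).

Let $W$ be the real span of the functions $\log|h|$, with $h\in\OO(V)^\times$.
The maximum principle applied to $h$ and $1/h$ gives $\sup_V|w|=\max_{\Gamma(V)}|w|$ for every rational combination $w$ of such functions, and hence for every $w\in W$.
So $W$ is finite dimensional. It is therefore closed, and ii) implies iii).

If iii) holds, the maps $(F^n\circ s)\cdot\prod_iu_i^{-\lfloor d^na_i\rfloor}$ are bounded lifts.
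\end{proof}

\begin{lemma}\label{lem forward}
For an endomorphism $f$ of $\PP^N$, one has $f(\Fat(f))\subset\Fat(f)$.
\end{lemma}

\begin{proof}
Let $u\in\Fat(f)$. Take a small connected affinoid neighbourhood $V_1$ of $f(u)$ in a chart with section $s_1$, and let $V_0$ be the connected component of $f^{-1}(V_1)$ containing $u$.
Then $f:V_0\to V_1$ is finite and flat of some degree $e$, and the iterates are bounded on $V_0$.
By Lemma \ref{lem green} and the relation $G\circ F=d\,G$, we can write $G\circ s_1\circ f=\sum b_i\log|h_i|$ with $h_i\in\OO(V_0)^\times$.
Summing over the fibres with multiplicities gives $e\,G\circ s_1=\sum b_i\log|\mathrm{Norm}(h_i)|$ on $V_1$. Hence $f(u)\in\Fat(f)$.
\end{proof}

\section{Almost periodicity on recurrent components}\label{sec almost}

In this section and in the next one, $k=\C_p$ and $f$ is as in Theorem \ref{thm a}.
Logarithms are taken in base $p$, so that $\log|k^\times|=\Q$. Our goal here is the following statement.

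\begin{theorem}\label{thm almost}
Let $\Omega$ be a recurrent invariant Fatou component. For every compact set $L\subset\Omega$ and every $\varepsilon>0$, there is an integer $t\ge1$ such that
\begin{equation}\label{eq almost}
\dist_L(f^{j+t},f^j)\le\varepsilon\qquad\text{for all }j\ge t.
\end{equation}
The sequence $f^{n!}$ converges locally uniformly on $\Omega$ to an analytic map $\rho$, and $\rho^{-1}(\Omega)$ is nonempty.
\end{theorem}

The main step concerns a single orbit.

\begin{prop}\label{prop precompact}
Let $x$ be a rigid point whose orbit $x_n=f^n(x)$ visits a compact subset of $\Fat(f)$ infinitely often.
Then this orbit is relatively compact in the metric space $\PP^N(\C_p)$.
\end{prop}

\subsection{Approximate linear recurrences}

\begin{lemma}\label{lem recurrence}
Let $(y_n)_{n\ge0}$ be a bounded sequence in $\C_p^{\,\nu}$. Suppose that for every $\varepsilon>0$ there exist integers $0\le n_0<\dots<n_r$, scalars $c_j$ with $\max_j|c_j|=1$, a finitely generated group $\Gamma$ of elements of absolute value $1$, and elements $\gamma_{j,m}\in\Gamma$ such that
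\[
\Big|\sum_{j=0}^rc_j\gamma_{j,m}\,y_{m+n_j}\Big|\le\varepsilon\qquad\text{for all }m\ge0.
\]
Then the set $\{y_n\}$ is relatively compact in $\C_p^{\,\nu}$.
\end{lemma}

\begin{proof}
We may assume that $|y_n|\le1$. Fix $\varepsilon<1$.
Choose a finite extension $k_0$ of $\Q_p$ such that the ring $R=k_0^\circ+\{|c|\le\varepsilon\}$ contains the $c_j$, a finite set of generators of $\Gamma$ together with their inverses, and the coordinates of $y_n$ for $n<n_r$. Then $\Gamma\subset R$, and every element of $R$ of absolute value $1$ is invertible in $R$.

Let $e(y)$ be the distance from $y$ to $k_0^\nu$. For $c\in R$ and $|y|\le1$ we have $e(cy)\le\max\{\varepsilon,|c|\,e(y)\}$.
Set $e^*=\sup_ne(y_n)\le1$. Let $i$ be the largest index with $|c_i|=1$, and choose $\theta<1$ such that $|c_j|\le\theta$ for $j>i$.
Dividing the relation by $c_i\gamma_{i,m}$, we get
\[
e(y_{m+n_i})\le\max\Big\{\varepsilon,\ \max_{j<i}e(y_{m+n_j}),\ \theta e^*\Big\}\qquad\text{for all }m\ge0.
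\]
By induction, $e(y_n)\le\max\{\varepsilon,\theta e^*\}$ for all $n$, so that $e^*\le\varepsilon$.
Since $k_0$ is locally compact and $\varepsilon$ is arbitrary, the sequence is totally bounded.
\end{proof}

\subsection{Proof of Proposition \ref{prop precompact}}

By compactness, there are affinoid domains $V$ and $V'\subset\Int V$ such that the iterates are bounded on $V$ and the set $S=\{n:x_n\in V'\}$ is infinite. We may assume that $V$ lies in $\Fat(f)$ and in the chart $z_0\ne0$.

We first choose lifts of the iterates that are compatible with a lift of the orbit. For $e\ge1$, let $\iota_e$ be the closed embedding $[z]\mapsto[z^{\otimes e}]$ of $\PP^N$.

\begin{lemma}\label{lem lifts}
There exist an integer $e\ge1$, lifts $\Phi_m$ of $\iota_e\circ f^m$ on $V$ and lifts $y_n$ of $\iota_e(x_n)$ with the following properties.
\begin{enumerate}
\item The numbers $|\Phi_m|_V$, $|y_n|$ and $|y_n|^{-1}$ are bounded.
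\item For every $n\in S$ there is a finitely generated group $\Gamma_n$ of elements of absolute value $1$ such that $\Phi_m(x_n)\in\Gamma_n\cdot y_{m+n}$ for all $m\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a polynomial map, take $e=1$, $\Phi_m=(1,f^m)$ and $y_n=(1,x_n)$.

For an endomorphism, write $G\circ s=\sum a_i\log|u_i|$ on $V$ as in Lemma \ref{lem green}.
Let $\hat x$ be a lift of $x$ and set $\hat x_n=F^n(\hat x)$. For $n\in S$ we have $\hat x_n=\lambda_n\,s(x_n)$ with $\lambda_n\in k^\times$, and so
\begin{equation}\label{eq slopes}
\sum_ia_i\log|u_i(x_n)|=d^n\,G(\hat x)-\log|\lambda_n|\qquad(n\in S).
\end{equation}
The numbers $\log|u_i(x_n)|$ are rational and bounded.
Suppose that $G(\hat x)$ is irrational, and take a $\Q$-linear form $\ell:\R\to\Q$ with $\ell(1)=0$ and $\ell(G(\hat x))=1$. Then $d^n=\sum\ell(a_i)\log|u_i(x_n)|$ is bounded on $S$, which is absurd.
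So $G(\hat x)$ is rational, and after rescaling $\hat x$ we may assume that $G(\hat x)=0$.
Then $G(\hat x_n)=0$ for all $n$, and $|\hat x_n|^{\pm1}$ is bounded.

Now \eqref{eq slopes} is a linear system in the $a_i$ with rational coefficients and rational right-hand side.
Hence $(a_i)$ is the sum of a rational solution and of a real combination of integral solutions of the homogeneous system.
Clearing denominators, we find an integer $e\ge1$, real numbers $t_j$ and units $u,v_1,\dots,v_l\in\OO(V)^\times$ such that
\[
e\,G\circ s=\log|u|+\sum_jt_j\log|v_j|,
\]
and such that $|\lambda_n^e\,u(x_n)|=|v_j(x_n)|=1$ for all $n\in S$ and all $j$. Set
\[
\Phi_m=(F^m\circ s)^{\otimes e}\cdot u^{-d^m}\prod_jv_j^{-\lfloor d^mt_j\rfloor},\qquad y_n=\hat x_n^{\otimes e}.
\]
Property i) holds because $\log|F^m\circ s|=d^m\,G\circ s+O(1)$. For $n\in S$ we have
\[
\Phi_m(x_n)=\big(\lambda_n^e\,u(x_n)\big)^{-d^m}\prod_jv_j(x_n)^{-\lfloor d^mt_j\rfloor}\cdot y_{m+n},
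\]
which gives ii).
\end{proof}

Fix $\varepsilon>0$. By fact iii) of \S\ref{sec affinoid}, there is a subspace $E\subset\OO(V')$ of finite dimension $r$ such that all the coordinates of all the $\Phi_m$ are within $\varepsilon$ of $E$.
Pick $n_0<\dots<n_r$ in $S$. The evaluations at the $r+1$ points $x_{n_j}$ are linearly dependent on $E$.
We thus obtain scalars $c_j$ with $\max|c_j|=1$ such that
\[
\Big|\sum_{j=0}^rc_j\,\Phi_m(x_{n_j})\Big|\le\varepsilon\qquad\text{for all }m\ge0.
\]
By Lemma \ref{lem lifts}, the sequence $(y_n)$ satisfies the assumption of Lemma \ref{lem recurrence}. It is therefore relatively compact. As it stays away from the origin and $\iota_e$ is a closed embedding, the orbit of $x$ is relatively compact in $\PP^N(\C_p)$.
\qed

\subsection{Proof of Theorem \ref{thm almost}}

By recurrence, there are a point $u\in\Omega$ and a sequence $n_i\to\infty$ such that $f^{n_i}(u)$ stays in a compact subset of $\Omega$.
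By Proposition \ref{prop bounded} ii), we may assume that $f^{n_i}$ converges pointwise to a continuous map $h$ on an open neighbourhood of $u$ in $\Omega$.
The open set $U=h^{-1}(\Omega)$ contains $u$.

Let $x$ be any rigid point of $U$. The points $x_{n_i}=f^{n_i}(x)$ stay in a compact subset of $\Omega$.
By Proposition \ref{prop precompact}, a subsequence converges for the chordal distance to a rigid point $y\in\Omega$.
Choose a ball $B(y,\delta)\subset\Omega$ on which all the iterates are $C$-Lipschitz, with $C\ge1$.
Given $0<\eta\le\delta/C$, there are integers $m\ge0$ and $t\ge1$ such that $x_m$ and $x_{m+t}$ lie in $B(y,\eta)$. By the ultrametric inequality,
\begin{equation}\label{eq one orbit}
\dist(x_{j+it},x_j)\le C\eta\qquad\text{for all }j\ge m\text{ and }i\ge0.
\end{equation}
Consequently, for any sequence $j_n\to\infty$, the functions $\dist(f^{j_n+n!},f^{j_n})$ tend to $0$ at every rigid point of $U$.
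By Proposition \ref{prop bounded} iii), they tend to $0$ uniformly on $L$.
It follows that \eqref{eq almost} holds for $t=n!$ as soon as $n$ is large enough.

By the ultrametric inequality again, $(f^{n!})$ is a locally uniform Cauchy sequence.
Near any point of $\Omega$, its terms of large index thus take their values in a fixed polydisk of a standard chart, and their coordinates converge in an affinoid algebra. So the limit $\rho$ is analytic.
Finally, \eqref{eq one orbit} shows that $\rho(x_m)\in B(y,\delta)\subset\Omega$.
\qed

\medskip

Let us record some consequences. The map $\rho$ commutes with $f$ and takes its values in the closure of $\Omega$. In the polynomial case, it takes its values in $\A^{N,\an}$.
With $L$, $\varepsilon$ and $t$ as in \eqref{eq almost}, we have $\dist_L(f^{j+n!},f^j)\le\varepsilon$ for $j,n\ge t$. Letting $n$ go to infinity gives
\begin{equation}\label{eq asymptotic}
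\dist(f^j,f^j\circ\rho)\to0\quad\text{locally uniformly on }\Omega.
\end{equation}
In the same way, we obtain
\begin{equation}\label{eq close}
\dist_L(f^{jt},\rho)\le\varepsilon\quad\text{and}\quad\dist_L(f^{jt}\circ\rho,\rho)\le\varepsilon\qquad\text{for all }j\ge1.
\end{equation}

\section{The limit retraction}\label{sec retraction}

This section contains the proof of Theorem \ref{thm a}. We begin with some ultrametric linear algebra, and then show that $\rho$ takes its values in the Fatou set.

\subsection{Products of matrices}

Given a sequence $(A_j)_{j\ge0}$ of square matrices over $K$, we write
\[
A_j^{(n)}=A_{j+n-1}\cdots A_{j+1}A_j .
\]
Every matrix can be made diagonal by multiplying it on both sides by elements of $\mathrm{GL}_N(K^\circ)$, and this does not change the norms of its exterior powers.
It follows that
\begin{equation}\label{eq wedge}
\|\Lambda^2(\Lambda^rA)\|=\|\Lambda^{r-1}A\|\cdot\|\Lambda^{r+1}A\|\qquad(1\le r\le N),
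\end{equation}
with $\Lambda^{N+1}A=0$. The next lemma is the ultrametric form of the avalanche principle \cite{GS}.

\begin{lemma}\label{lem avalanche}
Suppose that $\|A_j\|=a$, $\|A_{j+1}A_j\|=b$ and $\|\Lambda^2A_j\|\le c$ for all $j$, with $a^2c<b^2$.
Then $\|A_0^{(n)}\|=a\,(b/a)^{n-1}$ for all $n\ge1$.
\end{lemma}

\begin{proof}
We claim that three matrices with $\|X\|\,\|\Lambda^2Y\|\,\|Z\|<\|XY\|\,\|YZ\|$ satisfy
\[
\|XYZ\|\,\|Y\|=\|XY\|\,\|YZ\| .
\]
We may assume that $Y$ is diagonal and that its first entry is the largest. Write $Y=Y_0+E$, where $Y_0$ retains only this entry, so that $\|E\|\,\|Y\|=\|\Lambda^2Y\|$.
The assumption gives $\|XE\|<\|XY\|$, $\|EZ\|<\|YZ\|$ and $\|XEZ\|\,\|Y\|<\|XY\|\,\|YZ\|$.
It is thus enough to prove the equality for $Y_0$. In that case both sides are the product of $\|Y\|^2$ with the norms of the first column of $X$ and of the first row of $Z$.

The lemma holds for $n=1,2$. The inductive step is the claim applied to $(X,Y,Z)=(A_n,A_{n-1},A_0^{(n-1)})$.
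\end{proof}

\begin{lemma}\label{lem perturbation}
Let $(A_j)$ and $(B_j)$ be bounded sequences of $N\times N$ matrices, and let $0\le q\le N$. Assume that:
\begin{enumerate}
\item for all $r$ and $n$, the norm $\alpha_r(n)=\|\Lambda^rA_j^{(n)}\|$ does not depend on $j$;
\item the matrices $B_j$ are invertible, and $A_j-B_j\to0$;
\item the sequence $B_0^{(n)}$ is bounded, and $\Lambda^{q+1}B_0^{(n)}\to0$.
\end{enumerate}
Then $\alpha_{q+1}(n)\to0$.
\end{lemma}

\begin{proof}
The sequences $\alpha_r$ are submultiplicative, so $\sigma_r=\lim\alpha_r(n)^{1/n}$ exists. We have $\sigma_0=1$ and $\sigma_{N+1}=0$.
Let $r$ be the largest index at which $\sigma_r$ is maximal. It suffices to show that $\sigma_r=1$ and $r\le q$, since then $\sigma_{q+1}<1$. This is clear if $r=0$, so let $r\ge1$.

We have $\sigma_r\ge1$ and $\sigma_{r-1}\sigma_{r+1}<\sigma_r^2$. Fix a large integer $l$ and set $a=\alpha_r(l)$, $b=\alpha_r(2l)$. We can then choose $c>\alpha_{r-1}(l)\,\alpha_{r+1}(l)$ with $a^2c<b^2$.
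By \eqref{eq wedge}, Lemma \ref{lem avalanche} applies to the sequence $(\Lambda^rA_{jl}^{(l)})_j$. It gives $\alpha_r(nl)=a(b/a)^{n-1}$, whence $b/a=\sigma_r^l$.

Since $a,b,c$ are positive and $A_j-B_j\to0$, the matrices $\Lambda^rB_{jl}^{(l)}$ satisfy the same assumptions for $j\ge j_0$, with the same $a,b,c$. Therefore $\|\Lambda^rB_{j_0l}^{(nl)}\|=a\,\sigma_r^{(n-1)l}$.
As $B_0^{(j_0l)}$ is invertible, there is $\kappa>0$ such that
\[
\|\Lambda^rB_0^{(j_0l+nl)}\|\ge\kappa\,\sigma_r^{nl}\qquad\text{for all }n\ge1.
\]
By iii), the left-hand side is bounded, and it tends to $0$ if $r>q$. Hence $\sigma_r=1$ and $r\le q$.
\end{proof}

\begin{lemma}\label{lem block}
Let $(A_j)$ be a bounded sequence of $N\times N$ matrices, and let $T_j\subset K^N$ be subspaces of dimension $q$ with $A_j(T_j)=T_{j+1}$.
Suppose that there is $C$ such that $\|\Lambda^{q+1}A_j^{(n)}\|\le C$ and $C^{-1}|y|\le|A_j^{(n)}y|\le C|y|$, for all $j,n$ and all $y\in T_j$.
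Then $\sup_{j,n}\|A_j^{(n)}\|<\infty$.
\end{lemma}

\begin{proof}
The group $\mathrm{GL}_N(K^\circ)$ acts transitively on subspaces of dimension $q$. So we may assume that $T_j=K^q\times\{0\}$ and that
\[
A_j=\begin{pmatrix}U_j&E_j\\0&D_j\end{pmatrix}.
\]
We have $\|U_j^{(n)}\|\le C$ and $|\det U_j^{(n)}|\ge C^{-q}$.
Since $|\det U_j^{(n)}|\cdot\|D_j^{(n)}\|\le\|\Lambda^{q+1}A_j^{(n)}\|$, the matrices $D_j^{(n)}$ are bounded too.
The upper right block of $A_j^{(n)}$ is the sum of the terms $U_{i+1}^{(j+n-1-i)}E_iD_j^{(i-j)}$ for $j\le i<j+n$. It is bounded by the ultrametric inequality.
\end{proof}

An orbit along which the differentials are bounded is stable under perturbation, both of the initial point and of the map.

\begin{lemma}\label{lem shadow}
Let $(a_j)$ be an orbit in $K^N$ of an analytic map $g$, and set $A_j=Dg(a_j)$. Suppose that there is $C\ge1$ such that, for all $j$ and $n$,
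\[
\|A_j^{(n)}\|\le C\quad\text{and}\quad|g(a_j+w)-a_{j+1}-A_jw|\le C|w|^2\ \text{ for }|w|\le C^{-1}.
\]
Let $\delta\le C^{-3}$, and let $g_0$ be a map such that $|g_0-g|\le\delta$ on the balls $B(a_j,C^{-1})$.
If $|b-a_0|\le\delta$, then $|g_0^j(b)-a_j|\le C\delta$ for all $j$.
\end{lemma}

\begin{proof}
Set $w_j=g_0^j(b)-a_j$ and suppose that $|w_j|\le C\delta$ for $j<n$. For these indices, $w_{j+1}=A_jw_j+e_j$ with $|e_j|\le\max\{\delta,C^3\delta^2\}=\delta$.
Hence $w_n=A_0^{(n)}w_0+\sum_{j<n}A_{j+1}^{(n-1-j)}e_j$ has norm at most $C\delta$.
\end{proof}

\subsection{The image of the limit map}\label{sec image}

Let $\Omega$ be a recurrent invariant component and let $\rho$ be given by Theorem \ref{thm almost}.
By \eqref{eq close}, $f^{n!}\circ\rho$ converges to $\rho$. So $\rho\circ\rho=\rho$ on the nonempty open set $\Omega_0=\rho^{-1}(\Omega)$.
Let $M$ be the closed analytic subspace of $\Omega$ defined by the equation $\rho=\id$. Then $\rho(\Omega_0)=M$ and $f(M)\subset M$.

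The space $M$ is smooth, by an argument of H. Cartan \cite{Cartan}. Take coordinates centred at a rigid point of $M$, and let $P$ be the differential of $\rho$ at this point, which is a projection.
The map $\chi=P\circ\rho+(\id-P)\circ(\id-\rho)$ is tangent to the identity, and $\chi\circ\rho=P\circ\chi$. So $\rho$ is locally conjugate to $P$, and $M$ is smooth at all its rigid points.

Let $\Omega_1$ be a connected component of $\Omega_0$ that meets $M$. Then $\rho(\Omega_1)=M\cap\Omega_1$ is smooth and connected, of some dimension $q$.
By the identity principle, $D\rho$ has rank at most $q$ on $\Omega$, with equality outside a nowhere dense analytic subset.

\begin{prop}\label{prop image}
If $u\in\Omega$ lies in the closure of $\Omega_1$, then $\rho(u)\in\Fat(f)$.
\end{prop}

\begin{proof}
If $q=0$, then $\rho$ is constant and there is nothing to prove. Suppose that $q\ge1$.
After a linear change of coordinates, which is a homothety in the polynomial case, we may assume that $u$ and $\rho(u)$ lie in $\D^N$.
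Let $V\subset\Omega\cap\D^N$ be a connected $\delta$-saturated affinoid neighbourhood of $u$ such that $\rho(V)\subset\D^N$.

Choose a rigid point $u_0\in\Omega_1\cap\Int V$ and a $q\times q$ submatrix $H$ of $D\rho$ that is invertible at $u_0$. Denote by $I$ its set of rows and by $J$ its set of columns.
The set $\{\det H\ne0\}\subset V$ is path-connected and contains $\Gamma(V)$.
So for $\eta\in|k^\times|$ small enough, a connected component $V'$ of the affinoid domain $\{|\det H|\ge\eta\}\subset V$ contains both $\Gamma(V)$ and a neighbourhood of $u_0$.
Set $C_0=|H^{-1}|_{V'}$.

Let $\varepsilon<\min\{1,\delta/C_0\}$ be a positive number, small enough in terms of these data. By \eqref{eq close}, some iterate $g=f^t$ satisfies
\begin{equation}\label{eq g close}
|g^j-\rho|_V\le\varepsilon\quad\text{and}\quad|g^j\circ\rho-\rho|_V\le\varepsilon\qquad\text{for all }j\ge1.
\end{equation}
In particular, all these maps send $V$ into $\D^N$.
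Since $g$ is Lipschitz on $\D^N$ for the chordal distance, there is $r\in|k^\times|$, $r<1$, such that $g$ maps $B(a,r)$ into $\D^N$ whenever $a$ and $g(a)$ lie in $\D^N(K)$. For such $a$ and for $|w|\le r$, Cauchy's estimates give
\begin{equation}\label{eq taylor}
\begin{gathered}
\|Dg(a)\|\le r^{-1},\qquad\|Dg(a+w)-Dg(a)\|\le r^{-2}|w|,\\
|g(a+w)-g(a)-Dg(a)w|\le r^{-2}|w|^2 .
\end{gathered}
\end{equation}

\smallskip
\noindent\emph{Step 1. For every $\xi\in\Gamma(V)$, the point $\rho(\xi)$ is fixed by $g$.}

We look for a vector $w\in\OO(V')^N$, whose coordinates outside $J$ vanish, such that
\begin{equation}\label{eq implicit}
\rho(v+w(v))_I=g(\rho(v))_I\qquad\text{on }V'.
\end{equation}
By \eqref{eq cauchy}, the left-hand side equals $\rho_I+Hw+R(w)$, where $R$ is a power series in $w$ without terms of degree less than $2$, and whose coefficients of degree $m$ have norm at most $\delta^{-m}$.
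If $\varepsilon$ is small enough, the map $w\mapsto H^{-1}\big((g\circ\rho-\rho)_I-R(w)\big)$ is a contraction of the ball $\{|w|_{V'}\le C_0\varepsilon\}$. Its fixed point solves \eqref{eq implicit}.

Near $u_0$, the map $\rho$ factors through $M$ and $\rho_I$ has rank $q$. Hence the projection $z\mapsto z_I$ is étale on $M$ at $\rho(u_0)$, and it is injective on the rigid points of $M$ lying in some ball around $\rho(u_0)$.
If $\varepsilon$ is small enough and $v$ is a rigid point close to $u_0$, then $v+w(v)$ lies in $\Omega_1$, and both $\rho(v+w(v))$ and $g(\rho(v))$ are points of $M$ in this ball. By \eqref{eq implicit}, they are equal.
The identity principle now shows that
\[
\rho(v+w(v))=g(\rho(v))\qquad\text{on the whole of }V'.
\]

Let $v\in V'(K)$ lie over $\xi$. Since $|w(v)|<\delta$, we have $|\varphi(v+w(v))-\varphi(v)|<1$ for every $\varphi\in\OO(V)$ with $|\varphi|_V\le1$.
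So $v+w(v)$ has the same reduction as $v$, and it also lies over $\xi$. This proves that $g(\rho(\xi))=\rho(\xi)$.

\smallskip
\noindent\emph{Step 2. The differentials are bounded along the orbit of $\rho(v)$.}

We keep a point $v$ lying over $\xi\in\Gamma(V)$, and set $A_j=Dg(g^j(\rho(v)))$ and $B_j=Dg(g^j(v))$. These sequences are bounded by \eqref{eq taylor}. Let us check the assumptions of Lemma \ref{lem perturbation}.

By Step 1, all the points $g^j(\rho(v))$ lie over $\rho(\xi)$. The minors of $Dg^n$ are rational functions with coefficients in $k$, so i) holds.
Since $g$ is dominant and $k$ has characteristic zero, $\det Dg^n$ is a nonzero function on $V$, and so it does not vanish at $\xi$. Hence the $B_j$ are invertible. Moreover $A_j-B_j\to0$ by \eqref{eq asymptotic} and \eqref{eq taylor}, which gives ii).
Finally, $B_0^{(n)}=Dg^n(v)$ has norm at most $\delta^{-1}$. By \eqref{eq asymptotic} and Cauchy's estimates, its difference with
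\[
E_n=D(g^n\circ\rho)(v)=A_0^{(n)}\,D\rho(v)
\]
tends to $0$. As $E_n$ has rank at most $q$, we get iii).
We conclude that the matrices $\Lambda^{q+1}A_j^{(n)}$ are bounded.

Let $K^J\subset K^N$ be the coordinate subspace indexed by $J$. For $y\in K^J$ we have $|E_0y|\ge|y|/C_0$, whereas $\|E_j-E_0\|\le\varepsilon/\delta<1/C_0$ by \eqref{eq g close}. Thus $|E_jy|=|E_0y|$.
In other words, the subspaces $T_j=E_j(K^J)$ have dimension $q$, and $A_j$ maps $T_j$ isometrically onto $T_{j+1}$.
By Lemma \ref{lem block}, the matrices $A_j^{(n)}$ are bounded.

\smallskip
\noindent\emph{Step 3. Conclusion.}

The entries of $(Dg^n)\circ g^j\circ\rho$ are analytic functions on $V$. By Step 2, they are bounded on the finite set $\Gamma(V)$ independently of $j$ and $n$. So they are uniformly bounded on $V$.
In view of \eqref{eq taylor}, Lemma \ref{lem shadow} applies with $g_0=g$ to the orbit of $\rho(v)$, for every $K$ and every $v\in V(K)$, with a uniform constant.
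We obtain $\delta_1>0$ such that the $g$-orbit of $z$ remains in $\D^N(K)$ whenever $|z-\rho(v)|<\delta_1$.

Consider the open set
\[
\{(v,z)\in\Int V\times\A^{N,\an}:\ |z-\rho(v)|<\delta_1\}\subset\A^{2N,\an},
\]
and let $W$ be its image under the second projection. Smooth morphisms are open \cite[Corollary 3.7.4]{Berk2}, so $W$ is an open neighbourhood of $\rho(u)$.
We have shown that $g^j(W)\subset\D^N$ for all $j$. Hence $\rho(u)\in\Fat(g)=\Fat(f)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm a}}

The two cases exclude each other. Suppose that i) fails, that is, that $\Omega$ is recurrent, and keep the notation of \S\ref{sec image}.

Let $u\in\Omega$ lie in the closure of $\Omega_1$. The point $\rho(u)$ belongs to the closure of $\Omega$, and to $\Fat(f)$ by Proposition \ref{prop image}. So it belongs to $\Omega$. This means that $u\in\Omega_0$, and hence that $u\in\Omega_1$.
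Since $\Omega$ is connected, we get $\Omega_1=\Omega$. Thus $\rho$ is a retraction of $\Omega$ onto $M$, and $M$ is connected.

By \eqref{eq almost}, the sequence $f^{n!-1}$ converges to an analytic map $\rho'$ with $f\circ\rho'=\rho'\circ f=\rho$.
Its image lies in $f^{-1}(\Omega)\subset\Fat(f)$ and in the closure of $\Omega$, hence in $\Omega$.
Since $\rho$ commutes with $f$, we have $\rho\circ\rho'=\rho'$ by \eqref{eq asymptotic}. So $\rho'$ maps $\Omega$ to $M$, and its restriction to $M$ is the inverse of $f|_M$.

The convergence of $\dist(f^n,f^n\circ\rho)$ to $0$ is \eqref{eq asymptotic}.
Finally, let $L\subset\Omega$ be compact and let $L'\subset\Omega$ be a compact neighbourhood of $\rho(L)$. By Lemma \ref{lem saturated} and \eqref{eq close}, there is $t$ such that $f^{jt}(L)\subset L'$ for all $j\ge1$.
The orbit of $L$ is then contained in the compact set $\bigcup_{i<t}f^i(L\cup L')$.
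\qed

\section{Applications to Hénon maps}\label{sec henon}

In this section, $f$ is a Hénon map over $\C_p$. It permutes its Fatou components, and it has finitely many fixed points \cite{FM}.

Let us recall why $\Fat(f)$ is the interior of the set of points with bounded forward orbit. For $R$ large, each factor of $f$ preserves the region $\{|y|\ge|x|,\ |y|>R\}$, in which all orbits go to infinity. If a point $z$ and its image under a factor both avoid this region, then this image has norm at most $\max\{R,|z|\}$. So a bounded orbit starting at $z$ is bounded by $\max\{R,|z|\}$.

\subsection{A criterion for recurrence}

\begin{lemma}\label{lem criterion}
Let $x\in\Fat(f)$ be a rigid point such that $\sup_{j,n}\|Df^n(f^j(x))\|<\infty$.
Then the Fatou component containing $x$ is periodic and recurrent.
\end{lemma}

\begin{proof}
The orbit $x_j=f^j(x)$ is bounded, so Lemma \ref{lem shadow} applies to it and to its tails, over every extension $K$, with the same constant $C$.
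Taking $g_0=f$, we see that the open balls of radius $C^{-3}$ around the $x_j$ are contained in $\Fat(f)$.

Now pick $\delta<C^{-4}$. Choose a polynomial map $f_0$ and a point $b$, both defined over a finite extension $k_0$ of $\Q_p$, such that $|b-x|\le\delta$ and $|f_0-f|\le\delta$ on all the balls $B(x_j,1)$.
By Lemma \ref{lem shadow}, the points $x_j$ lie within $C\delta$ of a bounded subset of $k_0^2$.
Hence infinitely many of them lie in the same closed ball of radius $C\delta$, which is a compact connected subset of $\Fat(f)$.
The component containing this ball is periodic and recurrent. As $f$ is an automorphism, so is the component containing $x$.
\end{proof}

\subsection{Saddle points}

The following proposition replaces the use of Wiman's theorem on unstable manifolds in \cite{LP}, which is responsible for the condition on the Jacobian over $\C$.
We denote by $\eta_r\in\A^{1,\an}$ the Gauss point of the disk of centre $0$ and radius $r$. It is the only boundary point of the open disk $\{|t|<r\}$.

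\begin{prop}\label{prop saddle}
Let $\Omega$ be an invariant Fatou component, and let $o$ be a fixed point with multipliers $|\lambda|>1>|\mu|$.
Then no subsequence of $(f^n)$ converges to $o$ locally uniformly on $\Omega$.
\end{prop}

\begin{proof}
Choose affine coordinates in which $o=0$, $Df(0)=\mathrm{diag}(\lambda,\mu)$, and the nonlinear terms of $f$ have coefficients in $k^\circ$.
The equation $f(\psi(t))=\psi(\lambda t)$ has a formal solution $\psi(t)=(t,0)+\sum_{m\ge2}\psi_mt^m$ with coefficients in $k^\circ$. Indeed, it expresses $(\lambda^m-Df(0))\psi_m$ as a polynomial over $k^\circ$ in the previous coefficients, and $\|(\lambda^m-Df(0))^{-1}\|\le1$ for $m\ge2$.
So $\psi$ converges on the open unit disk. The equation extends it to a non-constant analytic map $\A^{1,\an}\to\A^{2,\an}$.

The map $(t,s)\mapsto\psi(t)+(0,s)$ is an isometric automorphism of $\D^2$. In the coordinates $(t,s)$, we have near the origin
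\[
f(t,s)=\big(\lambda t+s\,\alpha(t,s),\ s\,(\mu+\beta(t,s))\big),\qquad\alpha(0)=\beta(0)=0.
\]
Choose $r\in|k^\times|$ so small that $\Delta=\{|t|\le r,\ |s|\le r\}$ is mapped into $\D^2$, and that $|s\circ f|\le|s|$ and $\|Df-Df(0)\|\le1$ on $\Delta$.
On $\Delta$, the differential preserves the cone $\{|y_1|\ge|y_2|\}$ and multiplies the norm of its vectors by $|\lambda|$.
Since $Df^n$ is bounded at every rigid Fatou point, the orbit of such a point cannot remain forever in $\Delta$.

Suppose that a subsequence of $(f^n)$ converges to $o$. Pick a rigid point $x\in\Omega$ and a compact connected set $L\subset\Omega$ containing $x$ and $f(x)$. The closure $Y$ of $\bigcup_nf^n(L)$ is a compact subset of $\A^{2,\an}$, and $f(Y)\subset Y$.

Let $0<\varepsilon<r$ and $\Delta_\varepsilon=\{|t|<r,\ |s|\le\varepsilon\}$. There is $n_0$ with $f^{n_0}(L)\subset\Delta_\varepsilon$, and by the above there is a smallest $n>n_0$ with $f^n(L)\not\subset\Delta_\varepsilon$.
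We have $|s|\le\varepsilon$ on $f^n(L)$, so this connected set contains a point where $|t|\ge r$.
It also contains the point $f^n(x)\in f^{n-1}(L)$, where $|t|<r$.
Hence it contains a point whose $t$-coordinate is $\eta_r$.

Letting $\varepsilon$ go to $0$, we find a point of $Y$ with $t=\eta_r$ and $s=0$. This point is $\psi(\eta_r)$.
Then $\psi(\eta_{|\lambda|^nr})=f^n(\psi(\eta_r))$ lies in $Y$ for all $n$. By the maximum principle $\psi$ is bounded, which contradicts Liouville's theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm b}}

At a rigid point $x\in\Fat(f)$, the matrices $Df^n(x)$ are bounded and have determinant $(\Jac f)^n$. This proves iii).

If $|\Jac f|=1$, their inverses are bounded as well, and so are the matrices $Df^n(f^j(x))=Df^{n+j}(x)\,Df^j(x)^{-1}$.
By Lemma \ref{lem criterion}, every component is periodic and recurrent.
The retraction given by Theorem \ref{thm a} for a suitable iterate has a Jacobian of absolute value $1$, so it is the identity. Together with \eqref{eq close}, this proves ii).

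\medskip

Suppose now that $|\Jac f|<1$, and let $\Omega$ be a periodic component. Replacing $f$ by an iterate, we may assume that it is invariant.
It suffices to show that $\Omega$ is recurrent. Indeed, the retraction of Theorem \ref{thm a} then has zero Jacobian, so that $\dim M\le1$.

Let $B\subset\Omega$ be a closed ball around a rigid point $x$, and let $v$ be a $K$-point lying over the Gauss point of $B$. Set $A_j=Df(f^j(v))$.
The norm $\|A_j^{(n)}\|$ is the supremum of $\|(Df^n)\circ f^j\|$ on $B$. The sequences $(A_j)$ and $(A_0^{(n)})$ are bounded. We distinguish two cases, according to the value of $c=\inf_n\|A_0^{(n)}\|$.

\smallskip

Assume first that $c>0$, and let $y_n,y_n'$ be the columns of $A_0^{(n)}$.
If $|y_n|\ge|y_n'|$, we can write $y_n'=ay_n+w$ with $|a|\le1$ and $|w|=|\Jac f|^n/|y_n|\le|\Jac f|^n/c$.
For $n$ large we have $|A_nw|<c$. Since $y_{n+1}'=ay_{n+1}+A_nw$ and $\max\{|y_{n+1}|,|y_{n+1}'|\}\ge c$, it follows that $|y_{n+1}|\ge|y_{n+1}'|$.
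Up to exchanging the columns, we thus have $|y_n|\ge c$ for all large $n$.
As no $y_n$ vanishes, the numbers $|y_n|^{\pm1}$ are bounded, and Lemma \ref{lem block} applies with $q=1$ and $T_j=Ky_j$.
So the matrices $A_j^{(n)}$ are bounded, and $\Omega$ is recurrent by Lemma \ref{lem criterion}.

\smallskip

Assume next that $c=0$, so that $Df^{n_i}\to0$ uniformly on $B$ for some sequence $n_i\to\infty$.
The maps $f^{n_i}$ are uniformly bounded on $B$, and each of their Taylor coefficients of positive degree at $x$ tends to $0$, because $k$ has characteristic zero.
Hence $f^{n_i}-f^{n_i}(x)\to0$ on smaller balls, and then locally uniformly on $\Omega$ by Proposition \ref{prop bounded} iii).

Evaluating at $f(x)$, we see that $f-\id$ tends to $0$ along the bounded sequence $f^{n_i}(x)$.
Any cluster point of this sequence in $\A^{2,\an}$ is therefore a zero of $f-\id$. There are finitely many such zeros, and they are rigid.
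After extracting, we may assume that $f^{n_i}$ converges locally uniformly on $\Omega$ to a rigid fixed point $o$.

Since $|\Jac f|<1$, Proposition \ref{prop saddle} shows that both multipliers of $o$ have absolute value at most $1$. The powers of $Df(o)$ are then bounded, by the Cayley--Hamilton theorem.
Lemma \ref{lem shadow} gives $o\in\Fat(f)$. Thus $o\in\Omega$, and $\Omega$ is recurrent.
\qed

\section{Escaping components}\label{sec escaping}

In this section we prove Theorem \ref{thm c}, and $k$ is again arbitrary.

Our maps preserve the three coordinate lines of the plane, which form a heteroclinic cycle between three saddle points. Attracting cycles of this kind are classical in real Lotka--Volterra systems, see \cite{ML}.
Here the difficulty is to keep the iterates bounded on a connected set that joins a point to its image. Such a set surrounds a whole fundamental annulus of each side.
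We therefore choose $f$ to be close to a linear map along each side, in coordinates for which the passage from one side to the next is almost monomial.

\subsection{Construction of the maps}

Fix $\varpi\in k$ with $0<|\varpi|<1$ and set $\varepsilon=|\varpi|$. For $d\ge3$, consider the form of degree $d-1$
\begin{multline*}
P(a,b,c)=(a+b+c)^{d-3}\big(a^2+\varpi b^2+\varpi^{-1}c^2\\
+(\varpi^{-1}+\varpi^2)\,ab+(\varpi^{-2}+\varpi)\,ac+2bc\big).
\end{multline*}
It is chosen so that
\begin{equation}\label{eq P}
\begin{aligned}
P(1,x,0)&=(1+x)^{d-3}(1+x/\varpi)(1+\varpi^2x),\\
P(x,0,1)&=\varpi^{-1}P(1,x,0),\\
P(0,1,x)&=\varpi\,(1+x)^{d-3}(1+x/\varpi)^2.
\end{aligned}
\end{equation}
The indices of $z_0,z_1,z_2$ and of $P_0,P_1,P_2$ are taken modulo $3$.
Let $P_i$ be forms of degree $d-1$ whose coefficients differ from those of $P(z_i,z_{i+1},z_{i+2})$ by at most $\varepsilon^{d+4}$, and such that
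\[
f=[z_0P_0:z_1P_1:z_2P_2]
\]
is an endomorphism of $\PP^2$.
Such forms exist, since the last condition is Zariski open and is satisfied by $P_i=z_i^{d-1}$. For $k=\C_p$ and $\varpi=p$, they can be chosen with rational coefficients.

\subsection{Orbits near the triangle}

We write $a\approx b$ if $|a-b|<\varepsilon|b|$. This is an equivalence relation on $K^\times$, compatible with products. Set
\[
X=\{x\in\A^{1,\an}\setminus\{0\}:\ |1+\varpi^nx|>\varepsilon\ \text{ for all }n\in\Z\}.
\]
The set $X(K)$ is stable under multiplication by $\varpi^{\pm1}$ and under the relation $\approx$. Its points satisfy
\begin{equation}\label{eq holes}
|1+\varpi^nx|\ge\varepsilon\max\{1,|\varpi^nx|\}\qquad\text{for all }n\in\Z.
\end{equation}
Let $Q(x)=(1+x)(1+\varpi x)(1+\varpi^2x)$. For every integer $m$, define the rational functions
\[
x_m=\frac{z_{m+1}}{z_m},\qquad y_m=\frac{z_{m+2}}{z_m},\qquad t_m=\frac{x_my_m}{Q(x_m)} .
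\]

Fix an integer $s\ge d+11$ divisible by $3$. A pair of integers $(m,l)$ is called admissible if $m\ge s$ and $s-3m-3\le l\le s$.

\begin{defini}
Let $c\in X(K)$ with $\varepsilon<|c|<\varepsilon^{-2}$, and let $(m,l)$ be admissible. A point $z\in\PP^2(K)$ is in position $(m,l)$ with respect to $c$ if $z_m\ne0$, $x_m(z)\approx\varpi^lc$ and $t_m(z)\approx\varpi^{3m}$.
\end{defini}

For such a point, write $x,y,t$ for the values of $x_m,y_m,t_m$, and set $h=\max\{1,|x|\}$.
We have $x\in X(K)$, $|Q(x)|\le h^3$ and $\varepsilon^{s+1}\le|x|\le\varepsilon^{s-3m-5}$. Since $y=tQ(x)/x$, we get
\begin{equation}\label{eq y small}
|y|/h\le|t|\max\{|x|,|x|^{-1}\}\le\varepsilon^{s-5}\le\varepsilon^{d+6}.
\end{equation}

\begin{lemma}\label{lem position}
Let $z$ be in position $(m,l)$ with respect to $c$.
\begin{enumerate}
\item If $l>s-3m-3$, then $f(z)$ is in position $(m,l-1)$ with respect to $c$.
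\item If $l=s-3m-3$, then $z$ is also in position $(m+1,s)$ with respect to $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq holes}, the three quantities in \eqref{eq P} have absolute value at least $\varepsilon^{d+1}h^{d-1}$.
Normalize $z$ by $z_m=1$. The coefficients of $P$ have absolute value at most $\varepsilon^{-2}$, so by \eqref{eq y small} the values of $P_m,P_{m+1},P_{m+2}$ at $z$ differ from these three quantities by at most $\varepsilon^{d+4}h^{d-1}$.
Since $Q(x/\varpi)/Q(x)=(1+x/\varpi)/(1+\varpi^2x)$, we obtain
\[
x_m(f(z))=\frac{x}{\varpi}\,(1+\theta),\qquad y_m(f(z))=\varpi y\,\frac{Q(x/\varpi)}{Q(x)}\,(1+\theta'),
\]
with $|\theta|,|\theta'|\le\varepsilon^3$.
By \eqref{eq holes} again, $Q(x_m(f(z)))\approx Q(x/\varpi)$. Hence $t_m(f(z))\approx t$, which proves i).

If $l=s-3m-3$, then $|x|>\varepsilon^{-2s-2}$, so that $Q(x)\approx\varpi^3x^3$. Therefore
\[
x_{m+1}(z)=\frac yx=\frac{t\,Q(x)}{x^2}\approx\varpi^3tx\approx\varpi^sc .
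\]
In particular $Q(x_{m+1}(z))\approx1$. As $y_{m+1}(z)=1/x$, we find $t_{m+1}(z)\approx\varpi^3t\approx\varpi^{3(m+1)}$, which proves ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm c}}

Suppose first that $N=2$, and let $T$ be the triangle $\{z_0z_1z_2=0\}$. Consider the open set
\[
U=\{x_0\in X,\ \ \varepsilon<|x_0|<\varepsilon^{-2},\ \ |t_0-\varpi^{3s}|<\varepsilon^{3s+1}\}\subset\PP^{2,\an}.
\]
The coordinates $(x_0,t_0)$ identify it with the product of an open annulus with two closed disks removed and of an open disk. So $U$ is connected.

Every $z\in U(K)$ is in position $(s,0)$ with respect to $x_0(z)$.
By Lemma \ref{lem position}, for each $n$ there is an admissible pair $(m,l)$, \emph{independent of $z$}, such that $f^n(z)$ is in position $(m,l)$ with respect to $x_0(z)$.
The integer $m$ tends to infinity with $n$, and every admissible position with $m>s$ is attained.

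By \eqref{eq y small}, the lift of $f^n$ on $U$ normalized by $z_m=1$ has norm $\max\{1,|x_m\circ f^n|\}$.
This is within a factor $\varepsilon^{-2}$ of the constant $\max\{1,\varepsilon^l\}\in|k^\times|$.
After rescaling, we get bounded lifts. So $U$ is contained in a Fatou component $\Omega$.
If $z\in U(k)$ and $|x_0(z)|=1$, then $f(z)\in U$ by Lemma \ref{lem position}. Hence $\Omega$ is invariant, by Lemma \ref{lem forward}.

In position $(m,l)$, we have
\[
\frac{|z_0z_1z_2|}{|z|^3}=\frac{|t\,Q(x)|}{h^3}\le\varepsilon^{3m}.
\]
So the iterates tend to $T$ on $U$.
In position $(m,-m)$, we have $|1/x|\le\varepsilon^{m-1}$ and $|y/x|\le|tx|\le\varepsilon^{2m-2}$, so that the point is close to the vertex $\{z_m=z_{m+2}=0\}$.
Thus each vertex of $T$ is the limit on $U$ of a subsequence of iterates.
By Proposition \ref{prop bounded} iii), all these convergences hold locally uniformly on $\Omega$.

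Finally, suppose that a point of $\Omega$ lies on a side of $T$. Its orbit remains on this side, and yet it accumulates at the opposite vertex. This is impossible, so $\Omega\cap T=\emptyset$.

\medskip

For $N>2$, we view $\PP^2$ as the plane $\{z_3=\dots=z_N=0\}$, and extend $f$ to the endomorphism
\[
[z_0P_0:z_1P_1:z_2P_2:z_3^d:\dots:z_N^d].
\]
The function $\kappa=\max_{i\ge3}|z_i|/\max_{i\le2}|z_i|$ satisfies $\kappa\circ f\le C\kappa^d$ for some constant $C$. So there is $\kappa_0<1$ such that $\kappa\circ f^n$ decreases to $0$ on $\{\kappa<\kappa_0\}$.
The projection to $\PP^2$ commutes with $f$. The above argument then applies without change to the connected open set of points that project into $U$ and satisfy $|z_i/z_0|<\kappa_0$ for all $i\ge3$.
\qed

\end{document}
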